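# The Pierce–Birkhoff conjecture fails in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a piecewise polynomial function on $\mathbb R^4$ that is not a finite max–min of polynomials, or even of smooth functions near the origin. The Pierce–Birkhoff conjecture therefore fails on every real algebraic set of dimension at least four. We also disprove Madden's weaker Separation conjecture and give, for every $r$, a counterexample of class $C^r$ with only two polynomial pieces. All computations can be checked by hand.

## 1. Introduction

A function $f:\mathbb R^n\to\mathbb R$ is *piecewise polynomial* if $\mathbb R^n$ is a finite union of closed semialgebraic sets on each of which $f$ agrees with a polynomial. The Pierce–Birkhoff conjecture asserts that every such function has the form
$$f=\max_i\min_j g_{ij}\tag{1}$$
for finitely many polynomials $g_{ij}$.

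**Previous results.** Mahé [6] proved the conjecture for $n\le2$, and Wagner [8] proved it for smooth affine surfaces. Lai and Lim [1] proved it for hyperplane partitions.

Madden [5] showed that $f$ has the form (1) if and only if $f_\alpha-f_\beta\in\langle\alpha,\beta\rangle$ for all points $\alpha,\beta$ of the real spectrum. Here $f_\alpha$ is a polynomial representing $f$ at $\alpha$. The *separating ideal* $\langle\alpha,\beta\rangle$ is generated by the polynomials that are $\ge0$ at $\alpha$ and $\le0$ at $\beta$.

Lucas, Madden, Schaub and Spivakovsky [3] deduced the Pierce–Birkhoff conjecture from their *Connectedness conjecture*. This says that if $g_1,\dots,g_s\notin\langle\alpha,\beta\rangle$, then $\alpha$ and $\beta$ lie in one component of $\{g_1\cdots g_s\ne0\}$. The case $s=1$ is Madden's *Separation conjecture*, which corresponds to functions with two polynomial pieces; see [3, 4].

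In September 2026, Lai, Lim and Ren [2] disproved the Pierce–Birkhoff conjecture. Their paper proves a counterexample with $n=30$. It also reports, without describing them, Lean-verified counterexamples in dimensions down to $n=5$. This leaves the dimensions $3$ and $4$. Their printed example is built from forty quadratic forms and is not differentiable, and the paper does not address the Separation conjecture.

**New results.**

**Theorem 1.** *There is a piecewise polynomial function $f:\mathbb R^4\to\mathbb R$, defined over $\mathbb Q$, that has no representation (1) on any neighbourhood of the origin, even with $C^\infty$ functions $g_{ij}$.*

**Corollary 2.** *The Pierce–Birkhoff and Connectedness conjectures are false for every $n\ge4$, over every real closed field. Every algebraic subset of $\mathbb R^N$ of dimension at least four carries a piecewise polynomial function that is not a max–min of polynomials.*

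**Theorem 3.** *Let $r\ge0$ and $n=(4r+5)(8r+9)$. There are a quartic form $g$ on $\mathbb R^n$ and a union $U$ of components of $\{g>0\}$ such that the $C^r$ function*
$$f=g^{r+1}\ \text{ on }U,\qquad f=0\ \text{ elsewhere}$$
*has no representation (1) near the origin, even with $C^\infty$ functions $g_{ij}$. In particular, the Separation conjecture is false for $n\ge45$.*

The case $n=3$ is the only dimension left, and I do not settle it. Section 6 proves that the mechanism behind Theorem 1 cannot occur there.

**Method.** As in [2], a rescaling reduces the problem to polynomials of bounded degree. We rescale only three of the four variables and absorb the fourth, $x$, into the coefficient field $k=\mathbb R((x))$. We then exhibit three equations of degree $19$ over $k$ with two simple real solutions, at which every polynomial of degree $\le19$ over $k$ has the same sign. This is possible because the solutions are highly ramified over $k$.

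## 2. Three equations with two nearby solutions

Consider the following polynomials, each of degree $19$ in $(y,z,w)$:
$$
\begin{aligned}
F_1&=y^{10}w^9-z^{19}-x^2\,(y^4z^3-3yw^3),\\
F_2&=z^9-y^{19}-w^{19},\\
F_3&=w^9-y^9z^{10}-x\,(2y^6z^7w^5-3y^3z^4w^8-2zw^{11}).
\end{aligned}
$$
Assign the weights
$$\operatorname{wt}(x,y,z,w)=(3011,\,81,\,171,\,271).$$
The Laurent monomials
$$
P=\frac{y^{10}w^9}{z^{19}},\quad Q=\frac{z^9}{y^{19}},\quad u=\frac{xy^7}{z^{13}w^5},\quad \theta=\frac{w^3}{y^3z^3},\quad \sigma=\frac{xw^5}{y^3z^3}
$$
have weights $0,0,0,57,3610$ respectively. Direct substitution gives
$$
\begin{aligned}
G_1&:=F_1/z^{19}=P-1-\sigma u(1-3\theta),\\
G_2&:=F_2/y^{19}=Q-1-\sigma PQ/u,
\end{aligned}
$$
and $F_3/(y^9z^{10})=PQ-1-\sigma(2-3\theta-2\theta^2)$. Hence
$$
G_3:=\frac{F_3}{y^9z^{10}}-G_1-PG_2
=\sigma\left[\frac{(u-1)^2}{u}-3\theta(u-1)+2\theta^2+\frac{P^2Q-1}{u}\right].
$$

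On the positive orthant, introduce coordinates $(t,p,q,v)$ by
$$x=t^{3011},\qquad P=1+t^{3610}p,\qquad Q=1+t^{3610}q,\qquad u=1+t^{57}v.\tag{2}$$
The exponent vectors of $P,Q,u$ in $(y,z,w)$ have determinant $3011\neq0$. So $\log(y/t^{81})$, $\log(z/t^{171})$ and $\log(w/t^{271})$ are fixed linear combinations of $\log P$, $\log Q$ and $\log u$. Thus (2) does define coordinates, and every Laurent monomial $M$ in $x,y,z,w$ satisfies
$$M=t^{\operatorname{wt}M}(1+O(t)).\tag{3}$$
Here $O(t)$ denotes $t$ times a function of $(t,p,q,v)$ that is analytic near $\{0\}\times\mathbb R^3$. It follows that
$$
\begin{aligned}
t^{-3610}G_1&=p-1+O(t),\\
t^{-3610}G_2&=q-1+O(t),\\
t^{-3724}G_3&=(v-1)(v-2)+O(t).
\end{aligned}\tag{4}
$$

By the implicit function theorem, the system $F_1=F_2=F_3=0$ with $x=t^{3011}$ has two solutions $(y,z,w)=\alpha(t)$ and $\beta(t)$. They are convergent power series vanishing at $t=0$. As $t\to0$,
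$$(p,q,v)\to(1,1,1)\ \text{ along }\alpha,\qquad (p,q,v)\to(1,1,2)\ \text{ along }\beta.\tag{5}$$

The Laurent polynomial $u-1-\frac32\theta$ separates these solutions, but its numerator has degree $21$ in $(y,z,w)$. We now show that degree $19$ is not enough.

## 3. The two solutions have the same signs in degree 19

Index the monomials of degree $\le19$ in $y,z,w$ by
$$T=\{e\in\mathbb Z_{\ge0}^4:e_0+e_1+e_2+e_3=19\},\qquad M_e=y^{e_1}z^{e_2}w^{e_3}.$$
For $e\in\mathbb Z^4$ put $\operatorname{wt}e=81e_1+171e_2+271e_3$. On $T$ we have
$$0\le\operatorname{wt}e\le5149<2\cdot3011.$$
A *class* is an equivalence class of $T$ under congruence of weights modulo $3011$.

**Lemma 4.**

1. *Every class has at most two elements. Exactly three classes consist of two elements of equal weight.*
2. *Every other two-element class has the form $\{e,e'\}$, where $\operatorname{wt}e'=\operatorname{wt}e+3011$ and $M_{e'}/(xM_e)\in\{P/u,\ 1/u,\ PQ/u\}$.*
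3. *For a class as in part 2, no element of $T$ has weight congruent to $\operatorname{wt}e+57$ modulo $3011$.*

*Proof.* Put
$$a=(0,10,-19,9),\qquad b=(10,-19,9,0),\qquad c=(-11,3,-6,14).$$
These vectors have coordinate sum zero and weights $0,0,3011$. Their last three coordinates are the exponents of $P$, $Q$ and $xP/u$.

The cross product of $(10,-19,9)$ and $(-19,9,0)$ is the primitive vector $-(81,171,271)$. So $a,b$ form a basis of the integer vectors with sum zero and weight zero. Every integer vector with sum zero and weight $3011\,l$ is therefore of the form
$$ia+jb+lc=(10j-11l,\ \ 10i-19j+3l,\ \ -19i+9j-6l,\ \ 9i+14l)$$
with $i,j\in\mathbb Z$.

Let $\lambda=ia+jb+lc\ne0$ be a difference of two elements of a class. Its entries lie in $[-19,19]$, and after a change of sign $l\in\{0,1\}$.

* Suppose $l=0$. The first entry gives $|j|\le1$, and the third then gives $|i|\le1$. The second excludes $(i,j)=\pm(1,-1)$. So $\pm\lambda\in\{a,b,a+b\}$.
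* Suppose $l=1$. The first and last entries give $j\ge0$ and $i\le0$. The middle entries give $10|i|+19j\le22$ and $19|i|+9j\le25$. So $\lambda\in\{c,\ c-a,\ c+b\}$.

The second case proves part 2.

Write $\lambda=\lambda^+-\lambda^-$ for the decomposition into positive and negative parts. The pairs in $T$ with difference $\lambda$ are $\{\lambda^-+\nu,\ \lambda^++\nu\}$, where $\nu\ge0$ has the coordinate sum shown in the table.

| $\lambda$ | $\lambda^-$ | $\lambda^+$ | sum of $\nu$ |
|---|---|---|---|
| $a$ | $(0,0,19,0)$ | $(0,10,0,9)$ | 0 |
| $b$ | $(0,19,0,0)$ | $(10,0,9,0)$ | 0 |
| $a+b$ | $(0,9,10,0)$ | $(10,0,0,9)$ | 0 |
| $c$ | $(11,0,6,0)$ | $(0,3,0,14)$ | 2 |
| $c-a$ | $(11,7,0,0)$ | $(0,0,13,5)$ | 1 |
| $c+b$ | $(1,16,0,0)$ | $(0,0,3,14)$ | 2 |

The coordinatewise maximum of any two of these twelve vectors has sum at least $20$. So no element of $T$ belongs to two different pairs. The first three rows give one pair each. This proves part 1.

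For part 3, the table gives $\operatorname{wt}e\le16\cdot81+2\cdot271=1838$. An element of $T$ with weight congruent to $\operatorname{wt}e+57$ must therefore have weight exactly $\operatorname{wt}m+57$ for some $m\in\{e,e'\}$. It then equals $m+\delta$, where
$$\delta=(3,-3,-3,3)+ia+jb=(3+10j,\ \ -3+10i-19j,\ \ -3-19i+9j,\ \ 3+9i).$$
The entries of $\delta$ lie in $[-19,19]$. The outer entries force $i,j\in\{-2,-1,0,1\}$, and the middle entries leave six possibilities:
$$
\begin{gathered}
(13,-12,-13,12),\quad(3,-3,-3,3),\quad(3,-13,16,-6),\\
(-7,16,-12,3),\quad(-7,6,7,-6),\quad(-17,15,17,-15).
\end{gathered}
$$
Since $m+\delta\ge0$, the vector $m$ is coordinatewise at least one of
$$(0,3,3,0),\qquad(0,13,0,6),\qquad(7,0,12,0),\qquad(7,0,0,6).$$
Each of these four vectors exceeds each of the six vectors in the last three rows of the table by at least $3$ in some coordinate. But $m$ is one of those six vectors plus a vector $\nu\ge0$ of sum at most $2$. This is a contradiction. ∎

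Let $V$ be the $k$-vector space of polynomials in $k[y,z,w]$ of degree $\le19$. Evaluation at $\alpha$ or $\beta$, with $x=t^{3011}$, maps $V$ to $\mathbb R((t))$. The sign of a nonzero Laurent series is the sign of its leading coefficient.

**Proposition 5.** *For every $h\in V$, the series $h(\alpha)$ and $h(\beta)$ are both zero, both positive or both negative.*

*Proof.* Let $\mathcal B$ consist of one monomial from each class, together with the binomials $M_{e'}-xM_e$ for the classes in Lemma 4(2). By (2) and (3), such a binomial equals
$$t^{\operatorname{wt}e+3011+57}\,(-v+O(t)).$$
By (3) and (5), each element of $\mathcal B$ therefore has the same order at $\alpha$ and at $\beta$, and the same nonzero sign. By Lemma 4(3), these orders are pairwise distinct modulo $3011$.

The order of a nonzero element of $k$ is a multiple of $3011$. So the nonzero terms of a nontrivial $k$-linear combination of $\mathcal B$ have distinct orders, and the same term dominates at $\alpha$ and at $\beta$. Such a combination is thus nonzero, with the same sign, at both solutions.

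The polynomials $F_1,F_2,F_3$ vanish at both solutions. They are linearly independent over $k$, since they involve disjoint sets of monomials. Hence $\mathcal B\cup\{F_1,F_2,F_3\}$ is linearly independent. By Lemma 4(1), $|\mathcal B|=|T|-3$, so this set is a basis of $V$. The proposition follows. ∎

## 4. Proofs of Theorem 1 and Corollary 2

**The function.** Let $D=[\frac12,\frac32]^3$. For $(p,q,v)\in\partial D$,
$$\max\{|p-1|,\ |q-1|,\ |(v-1)(v-2)|\}\ge\tfrac14.$$
On the other hand, suppose that $(p,q,v)\in D$ and $\max_i|F_i|\le x^3=t^{9033}$. The denominators $z^{19}$, $y^{19}$ and $y^9z^{10}$ have weight at most $3249$. So for small $t$, each $|G_i|$ is at most a constant times $t^{5784}$.

Comparing with (4), we can choose a rational $t_0\in(0,1)$ such that
$$\max_i|F_i|>x^3\quad\text{whenever }0<t\le t_0\text{ and }(p,q,v)\in\partial D.\tag{6}$$

Put $x_0=t_0^{3011}$. Let $\Omega$ be the set of points of the positive orthant with $x<x_0$ and $(p,q,v)\in\operatorname{int}D$. It is open and semialgebraic over $\mathbb Q$. Define
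$$
\varphi=\max\Bigl\{0,\ x^3\Bigl(1-\frac{x}{x_0}\Bigr)-\max_i|F_i|\Bigr\}\ \text{ on }\Omega,\qquad \varphi=0\ \text{ elsewhere}.
$$

This function is continuous on $\mathbb R^4$. At boundary points of $\Omega$ with $x=0$ or $x=x_0$, this follows from the bound $0\le\varphi\le x^3(1-x/x_0)$ on $\Omega$. Every other boundary point has $(p,q,v)\in\partial D$, by compactness of $D$, and $\varphi$ vanishes near it by (6).

Now define
$$
f(x,Y,Z,W)=\begin{cases}x^{76}\,\varphi\bigl(x,\,Y/x^4,\,Z/x^4,\,W/x^4\bigr),&x>0,\\[2pt] 0,&x\le0.\end{cases}
$$
The function $f$ is semialgebraic. It is continuous because $0\le f\le|x|^{79}$. Since $76=4\cdot19$, each
$$\widehat F_i=x^{76}F_i(x,Y/x^4,Z/x^4,W/x^4)$$
is a polynomial. At every point, $f$ agrees with one of the seven polynomials
$$0,\qquad x^{79}(1-x/x_0)\pm\widehat F_i\quad(i=1,2,3).$$
The seven sets of agreement are closed and semialgebraic. So $f$ is piecewise polynomial.

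**The obstruction.** Consider the arcs
$$\widehat\alpha(t)=(x,\,x^4\alpha(t)),\qquad\widehat\beta(t)=(x,\,x^4\beta(t)),\qquad x=t^{3011}.$$
For small $t>0$, (5) shows that $(x,\alpha(t))\in\Omega$ and $(x,\beta(t))\notin\Omega$. Therefore
$$f(\widehat\alpha)=x^{79}+O(x^{80}),\qquad f(\widehat\beta)=0.\tag{7}$$

Suppose that (1) holds near the origin with smooth $g_{ij}$. Take the Taylor polynomial of $g_{ij}$ of degree $79$ at the origin, and delete its monomials of degree $\ge20$ in $(Y,Z,W)$. Along both arcs, the Taylor remainder and the deleted terms are $O(x^{80})$.

Substituting $(Y,Z,W)=x^4(y,z,w)$ in what remains gives a polynomial $h_{ij}\in V$ with
$$g_{ij}(\widehat\alpha)=h_{ij}(\alpha)+O(x^{80}),\qquad g_{ij}(\widehat\beta)=h_{ij}(\beta)+O(x^{80}).$$
By (7), for small $t>0$ the expression
$$\max_i\min_j\bigl(h_{ij}-\tfrac12x^{79}\bigr)$$
is positive at $\alpha(t)$ and negative at $\beta(t)$. But by Proposition 5, each of the finitely many polynomials $h_{ij}-\frac12x^{79}$ has the same sign at both points for small $t$. The sign of a max–min depends only on the signs of its entries. This contradiction proves Theorem 1. ∎

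*Proof of Corollary 2.* An algebraic set $S\subset\mathbb R^N$ of dimension $\ge4$ contains a smooth four-dimensional submanifold. Choose an affine map $\pi:\mathbb R^N\to\mathbb R^4$ that sends an open piece of this submanifold diffeomorphically onto a neighbourhood of $0$. Then $f\circ\pi$ is piecewise polynomial on $S$. A representation (1) of it would give a smooth representation of $f$ near $0$, contradicting Theorem 1.

For $S=\mathbb R^n$, take $\pi$ to be a coordinate projection, so that $f\circ\pi$ is defined over $\mathbb Q$. The existence of a representation (1) with prescribed index sets and degrees is then a first-order sentence. It is false in $\mathbb R$, and hence in every real closed field by Tarski's transfer principle. The piecewise polynomial presentation transfers in the same way. The Connectedness conjecture fails because it implies the Pierce–Birkhoff conjecture [3, Theorem 2.1]. ∎

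## 5. Smooth counterexamples with two pieces

The idea of hiding the sign of a determinant behind a system of quadrics appears in [2]. We use a different system, which hides the sign from all polynomials up to a prescribed degree.

Put $s=4(r+1)$ and $m=s+1$. Give $E=\mathbb R^{s+1}\oplus\mathbb R^s$ the standard symmetric bilinear form of signature $(s+1,s)$. We work on $E^m$, which has dimension $(4r+5)(8r+9)$.

Write a point $X=(X_1,\dots,X_m)\in E^m$ as a pair of matrices $A\in\mathbb R^{m\times m}$ and $B\in\mathbb R^{s\times m}$. Its Gram matrix is
$$C(X)=A^{\mathsf T}A-B^{\mathsf T}B.$$
Define
$$g=(\operatorname{tr}C)^2-s\operatorname{tr}(C^2),\qquad U=\{g>0,\ \det A>0\}.$$

If $C$ is not definite, then at most $s$ of its eigenvalues have the sign of $\operatorname{tr}C$, and Cauchy–Schwarz gives $g\le0$. Also, $C$ is never negative definite, because $B$ has a nonzero kernel. Thus $g>0$ implies that $C$ is positive definite, and hence that $\det A\ne0$.

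So $U$ is a union of components of $\{g>0\}$. The derivatives of $g^{r+1}$ of order $\le r$ vanish on $\{g=0\}$. The function $f$ of Theorem 3 is therefore piecewise polynomial and of class $C^r$.

Let $J$ be the ideal generated by the entries of $C$, and let $\Delta\subset E^m$ be its real zero set.

**Lemma 6.** *A polynomial of degree $\le s$ that vanishes on $\Delta$ belongs to $J$.*

*Proof.* Both $J$ and the vanishing ideal of $\Delta$ are homogeneous and stable under the action of $GL_m$ on columns. The forms of degree $d\le s$ vanishing on $\Delta$ constitute a polynomial representation of $GL_m$ of degree $d$. It is generated by highest weight vectors. Their weights are partitions of $d$, so they involve only $X_1,\dots,X_s$.

It therefore suffices to show that the entries of the Gram matrix of $s$ vectors of $E$ generate the full ideal of their real zero set.

Let $\mathcal Z\subset(E\otimes\mathbb C)^s$ be the complex zero set of these $s(s+1)/2$ equations. The tuples in $\mathcal Z$ of rank $\rho\le s$ fibre over the Grassmannian of isotropic $\rho$-planes. They form a stratum of dimension
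$$\rho(2s+1-\rho)-\tfrac12\rho(\rho+1)+\rho s.$$
This increases by $3s+2-3\rho>0$ on passing from $\rho-1$ to $\rho$.

The stratum $\rho=s$ has codimension $s(s+1)/2$. It is irreducible, because maximal isotropic subspaces in odd dimension form a single connected family. Every component of $\mathcal Z$ has codimension at most the number of equations. So $\mathcal Z$ is an irreducible complete intersection.

The equations have independent differentials at points of rank $s$. A generically reduced complete intersection is reduced, so they generate a prime ideal. Finally, $E$ contains a real isotropic $s$-plane. Hence $\mathcal Z$ has a smooth real point, and its real points are Zariski dense. ∎

**Lemma 7.** *For any finite set $\mathcal H$ of nonzero forms of degree $\le s$, there are points $X_+\in U$ and $X_-\in\{g>0\}\setminus U$ at which each $h\in\mathcal H$ has the same nonzero sign.*

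*Proof.* For $h\in\mathcal H$, let $l\ge0$ be maximal with $h\in J^l$. Write
$$h(X)=\Phi_h(X,C(X)).$$
Here $\Phi_h(X,C)$ is a form of degree $l$ in the entries of a variable symmetric matrix $C$, and its coefficients are forms in $X$ of degree $\deg h-2l$. These coefficients do not all vanish on $\Delta$, since otherwise Lemma 6 would give $h\in J^{l+1}$.

The set $\Delta$ is the image of the connected analytic manifold $SO(m)\times\mathbb R^{s\times m}$ under
$$(O,B)\mapsto\Bigl(O\tbinom{B}{0},\ B\Bigr).$$
So we can choose $X_0=(A_0,B_0)\in\Delta$ and a symmetric matrix $C_0$ with $\Phi_h(X_0,C_0)\ne0$ for all $h\in\mathcal H$. We can take $C_0$ so close to the identity that it is positive definite and satisfies $(\operatorname{tr}C_0)^2>s\operatorname{tr}(C_0^2)$.

Since $A_0$ is singular, it has two polar decompositions $A_0=O_\pm(A_0^{\mathsf T}A_0)^{1/2}$, with $O_\pm$ orthogonal and $\det O_\pm=\pm1$. For $\varepsilon>0$ put
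$$X_\pm=\bigl(O_\pm(A_0^{\mathsf T}A_0+\varepsilon C_0)^{1/2},\ B_0\bigr).$$
Then $C(X_\pm)=\varepsilon C_0$, so $g(X_\pm)>0$. Moreover $X_+\in U$ and $X_-\notin U$. Both points tend to $X_0$ as $\varepsilon\to0$. Hence
$$h(X_\pm)=\varepsilon^l\bigl(\Phi_h(X_0,C_0)+o(1)\bigr),$$
and any sufficiently small $\varepsilon$ works. ∎

*Proof of Theorem 3.* Suppose that (1) holds near $0$ with smooth $g_{ij}$. Let $h_{ij}$ be the Taylor polynomial of degree $s$ of $g_{ij}-\frac12g^{r+1}$. Apply Lemma 7 to the nonzero homogeneous components of all the $h_{ij}$. For small $t>0$, each $h_{ij}$ then has the same sign at $tX_+$ and at $tX_-$. On the other hand,
$$\max_i\min_jh_{ij}(tX_\pm)=\pm\tfrac12\,g(X_\pm)^{r+1}\,t^s+O(t^{s+1}).$$
This is a contradiction.

Now take $r=0$, so that $n=45$, and add unused variables if $n>45$. By Madden's criterion there are points $\alpha,\beta$ of the real spectrum with $f_\alpha-f_\beta\notin\langle\alpha,\beta\rangle$. We may take the representative to be $g$ on the constructible set $\widetilde U$ associated with $U$, and $0$ off it.

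So $g\notin\langle\alpha,\beta\rangle$, and exactly one of $\alpha,\beta$ lies in $\widetilde U$. Since $\widetilde U$ is open and closed in $\{g\ne0\}$, no component of $\{g\neq0\}$ contains both points. Thus the Separation conjecture fails. ∎

## 6. Why the construction stops at dimension four

The method of Section 4 would give a counterexample in $\mathbb R^3$ if Proposition 5 had an analogue in two variables over $k$. Bézout's theorem rules this out. Let $K=\bigcup_e\mathbb R((x^{1/e}))$ be the ordered field of real Puiseux series.

**Proposition 8.** *Suppose that every polynomial in $k[y,z]$ of degree $\le d$ has the same sign at $\alpha\in K^2$ and at $\beta\in K^2$. Suppose also that $\alpha$ is an isolated solution, over $\bar k$, of a system of such polynomials. Then $\alpha=\beta$.*

*Proof.* Let $G\ne0$ vanish at $\alpha$ and have the least possible degree $a$. It is irreducible over $k$. Since $\alpha$ is isolated, some polynomial of degree $\le d$ vanishes at $\alpha$ and is not divisible by $G$. Let $H$ be one of least degree $b$, so that $a\le b\le d$. Both $G$ and $H$ also vanish at $\beta$.

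The space $L$ of polynomials of degree $<b$ modulo $G$ has dimension
$$N=ab-\tfrac12a(a-1)>\tfrac12ab.$$
Evaluation embeds $L$ in $k(\alpha)$, and by the sign hypothesis also in $k(\beta)$.

If $\alpha$ and $\beta$ are not conjugate over $k$, Bézout's theorem gives
$$ab\ge[k(\alpha):k]+[k(\beta):k]\ge2N,$$
which is impossible.

If they are conjugate and distinct, then $k(\alpha)=k(\beta)=\mathbb R((x^{1/e}))$ for some even $e\le ab$, and the conjugation is $x^{1/e}\mapsto-x^{1/e}$. By the sign hypothesis, every nonzero element of $L$ has even order in $x^{1/e}$. Since $k$ is complete, these orders occupy $N$ distinct classes modulo $e$. So $e\ge2N>ab$, again a contradiction. ∎

Proposition 8 excludes only this mechanism. It does not prove the conjecture in dimension three.
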